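\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\emb}{\hookrightarrow}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{cor}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[Theorem]{Remark}
\newtheorem{defn}[Theorem]{Definition}
\newtheorem{example}[Theorem]{Example}

\title{Large symplectic ellipsoids in higher projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Call the ellipsoid $E(a_1,\dots,a_n)$ large if $\sum 1/a_i<n+1$. For every $n$ we determine which large ellipsoids embed symplectically into the ball of capacity $1$ or into $\bP^n$. The obstruction comes from mutations of disk potentials, together with Tonkonog's theorem on their periods.
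\end{abstract}

\tableofcontents

\section{Introduction}

For $a\in\bR^n_{>0}$ with $n\geq 2$, consider the ellipsoid $E(a)=\{z\in\bC^n:\sum\pi|z_i|^2/a_i\le 1\}$. We ask when it embeds symplectically into the ball $B(\mu)=E(\mu,\dots,\mu)$, or into $\bP^n$ with lines of area $1$. We write $E(a)\emb M$ if $E(\lambda a)$ embeds into $M$ for every $\lambda<1$. We call $E(a)$ \emph{large} if
\[ \frac1{a_1}+\dots+\frac1{a_n}<n+1. \]
Equivalently, its interior contains the product of $n$ circles of area $1/(n+1)$, which is the size of the Clifford torus in $\bP^n$.

For $n=2$ the problem was solved by McDuff and Schlenk \cite{MS12}, and the large ellipsoids account for their Fibonacci staircase. For $n\ge3$ it is mostly open. Buse and Hind \cite{BH11} settled a range of cases using volume and Ekeland--Hofer capacities, and in \cite{BH13} they asked for methods to obstruct full fillings of the six-dimensional ball. Further obstructions are known for the stabilised problem, where $n-2$ of the axes are very long; see \cite{HK14,CGH18,Sie19,MSi24}. The closest earlier work is \cite{Fai25}, which bounds the embedding capacity from below in terms of the Lagrangian capacity $(\sum 1/a_i)^{-1}$.

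Our method comes from Chanda, Hirschi and Wang \cite{CHW23}. They lift Vianna's tori \cite{Via16} to $\bP^n$, show that the potentials of the lifts are related by mutations in only two of the variables, and follow their Newton polytopes by induction along the Markov tree. We use an induction of this kind to obstruct embeddings. A large ellipsoid in $\bP^n$ contains a monotone torus, and the ellipsoid must fit inside the dual of the Newton polytope of its potential. We show that this potential always lies on one of two chains of two-variable mutations.

The ellipsoids at the ends of the argument are the following. Set $r_0=s_0=1$ and
\[ r_{j+1}=3-\frac1{r_j},\qquad s_{j+1}=2-\frac1{2s_j}, \]
so that $(r_j)=(1,2,\frac52,\frac{13}5,\dots)$ and $(s_j)=(1,\frac32,\frac53,\frac{17}{10},\dots)$. An ellipsoid is \emph{perfect} if, up to the order of its axes, it is
\[ E\Bigl(\frac1{r_j},\,r_j,\,1,\dots,1\Bigr)\qquad\text{or, for } n\ge3,\qquad E\Bigl(\frac1{s_j},\,2s_j,\,\frac12,\,1,\dots,1\Bigr) \]
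for some $j\ge0$. Perfect ellipsoids are large and have the volume of $B(1)$.

\begin{Theorem}\label{thm:main}
For a large ellipsoid $E(a)\subset\bC^n$ the following are equivalent:
\begin{enumerate}
\item $E(a)\emb B(1)$;
\item $E(a)\emb\bP^n$;
\item $E(a)$ is contained in a perfect ellipsoid.
\end{enumerate}
The same holds for every convex toric domain that contains a large ellipsoid.
\end{Theorem}

Let $c(a)=\inf\{\mu: E(a)\emb B(\mu)\}$ and $h(a)=(n+1)/\sum a_i^{-1}$. To a perfect ellipsoid $E(b)$ attach the open cone $C_b=\{a:\max_i a_i/b_i<h(a)\}$, which contains $b$.

\begin{cor}\label{cor:capacity}
The cones $C_b$ are pairwise disjoint. We have $c(a)=\max_i a_i/b_i$ on $C_b$, and $c(a)\ge h(a)$ outside the union of the cones. In particular, if $(a_1\cdots a_n)^{1/n}<h(a)$, then $E(a)$ fully fills a ball if and only if it is a rescaled perfect ellipsoid.
\end{cor}

\begin{cor}\label{cor:quadric}
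Let $Q^n\subset\bP^{n+1}$ be a smooth quadric and suppose $\sum1/a_i<n$. Then $E(a)\emb Q^n$ if and only if, up to the order of the axes, $E(a)\subset E(1/s_j,2s_j,1,\dots,1)$ for some $j$.
\end{cor}

\begin{cor}\label{cor:wps}
Suppose $\gcd(k_1,\dots,k_n)=1$ and $\bP(1,k_1,\dots,k_n)$ has a $\bQ$-Gorenstein smoothing to $\bP^n$. Then there are positive integers $x,y$ such that $(k_1,\dots,k_n)$ is a permutation of
\begin{align*}
&(x^2,\,y^2,\,xy,\dots,xy) &&\text{with } 1+x^2+y^2=3xy,\quad\text{or}\\
&(x^2,\,2y^2,\,4xy,\,2xy,\dots,2xy) &&\text{with } 1+x^2+2y^2=4xy.
\end{align*}
\end{cor}

Degenerations of both kinds are constructed in \cite{DLT26}. For $n=3$, Corollary \ref{cor:wps} is the case of DeVleming's conjecture \cite{DeV19,CL26} in which one weight equals $1$.

\begin{remark}
The embeddings in Theorem \ref{thm:main} follow from known results; the new content is that there are no others. Outside the closures of the cones $C_b$ we prove only a lower bound for $c$. The obstruction relies on the preprint \cite{Ton18}. As far as we recall, \cite{Fai25} also combines a monotone torus with that work, and we do not claim this combination as new. Lemma \ref{lem:support} is a version of the flux constraint of \cite{STV}. The series in \S\ref{sec:wall} resemble the ellipsoidal superpotentials of \cite{MSi23}, and mutations were used to construct four-dimensional ellipsoid embeddings in \cite{CV22}.
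\end{remark}

\section{Geometric Preliminaries}

This section collects the two geometric inputs. We first restrict the disks on the monotone torus inside a large ellipsoid. We then describe the perfect ellipsoids as lifts of four-dimensional ones.

Throughout, vectors are compared entrywise and $|k|=\sum k_i$. We put $E_\eta=E(1/\eta_1,\dots,1/\eta_n)$. Thus $E_\eta$ is large when $|\eta|<n+1$, and $E_\eta\subset E_{\eta'}$ when $\eta\ge\eta'$.

\subsection{The central torus}
Let $I(z)=(\pi|z_1|^2,\dots,\pi|z_n|^2)$. By a \emph{convex toric domain} we mean $X_\Omega=I^{-1}(\Omega)$, where $\Omega\subset\bR^n_{\ge0}$ is compact and convex. We write $X_\Omega\emb M$ if $X_{\lambda\Omega}$ embeds into $M$ for all $\lambda<1$. Put $p_0=\frac1{n+1}(1,\dots,1)$ and $T=I^{-1}(p_0)$.

Suppose $X_\Omega$ contains a large ellipsoid $E_\eta$, and let $\phi\colon X_\Omega\to\bP^n$ be a symplectic embedding. We call $L=\phi(T)$ its \emph{central torus}. The group $H_2(\bP^n,L;\bZ)$ is freely generated by the class $A$ of a line and the classes $\beta_1,\dots,\beta_n$ of the coordinate disks. The class $A$ has area $1$ and Maslov index $2(n+1)$, while $\beta_i$ has area $1/(n+1)$ and Maslov index $2$. Hence $L$ is monotone, and its classes of Maslov index $2$ are
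\[ \beta=dA-\sum k_i\beta_i\qquad\text{with } |k|=(n+1)d-1. \]
To such a class we attach the monomial $x^{-k}$, and we call $d$ the \emph{degree} of this monomial.

Let $n_\beta$ be the signed count of $J$-holomorphic disks in class $\beta$ through a generic point of $L$, for a generic compatible $J$. By monotonicity it is independent of $J$, and only finitely many $n_\beta$ are nonzero. The \emph{disk potential} of $L$ is $W_L=\sum n_\beta x^{-k}$.

\begin{lemma}\label{lem:support}
If $n_\beta\ne0$, then $k\cdot p\le d$ for all $p\in\Omega$. In particular, $d\ge0$ and $k\le d\eta$.
\end{lemma}

\begin{proof}
It suffices to treat $p\ne p_0$ in the interior of $\Omega$. Over the interior we have $\omega=\sum dI_i\wedge d\theta_i$ with $\theta_i\in\bR/\bZ$. Extend $w_1=p-p_0$ to a basis $w_1,\dots,w_n$ of $\bR^n$. Write $I=p_0+\sum y_lw_l$ and $d\vartheta_l=w_l\cdot d\theta$, so that $\omega=\sum dy_l\wedge d\vartheta_l$.

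There is a smooth function $\chi(y)$, compactly supported in the interior of $\Omega$, with $\chi(0)=1$ and $\partial\chi/\partial y_1>-1$. Indeed, take a function of $y_1$ that is supported in a small neighbourhood of $[0,1]$, equals $1$ at $0$, and has derivative greater than $-1$. Multiply it by a bump function of $y_2,\dots,y_n$ with small support.

The form $\chi\,d\vartheta_1$ extends by zero to $\bP^n$, and we set $\omega'=\omega+d(\chi\,d\vartheta_1)$. Near the support of $\chi$ define an $\omega$-compatible $J$ by
\[ J\partial_{y_1}=\epsilon\,\partial_{\vartheta_1},\qquad J\partial_{y_l}=\partial_{\vartheta_l}\quad(l\ge2), \]
and extend it compatibly to $\bP^n$. In this region every tangent vector is $V=\xi+J\zeta$, with $\xi$ and $\zeta$ in the span of the $\partial_{y_l}$. We have $\omega'(V,JV)=Q(\xi)+Q(\zeta)$, where
\[ Q(\xi)=\epsilon\Bigl(1+\frac{\partial\chi}{\partial y_1}\Bigr)\xi_1^2+\epsilon\,\xi_1\sum_{l\ge2}\frac{\partial\chi}{\partial y_l}\,\xi_l+\sum_{l\ge2}\xi_l^2 . \]
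For small $\epsilon>0$ the form $Q$ is positive definite at every point. So $\omega'$ tames $J$, and also any small generic perturbation of $J$. Since $n_\beta\neq0$, the perturbed structure has a holomorphic disk $u$ in class $\beta$. By Stokes' theorem,
\[ 0<\int u^*\omega'=(d-k\cdot p_0)-k\cdot w_1=d-k\cdot p. \]
For the last claim, take $p$ to be the vertices of the simplex $I(E_\eta)$.
\end{proof}

In degree $0$ the lemma allows only the classes $\beta_i$.

\begin{lemma}\label{lem:basic}
We have $n_{\beta_i}=\pm1$ for every $i$.
\end{lemma}

\begin{proof}
Let $H=\eta\cdot I$, let $\alpha$ be the radial Liouville form on $\bC^n$, and fix $h_0$ with $H(T)<h_0<1$. Choose a compatible $J$ that preserves the contact hyperplanes $\ker\alpha\cap\ker dH$ on the shell $\{h_0\le H\le1\}$. Then $(dH\wedge\alpha)(V,JV)\ge0$ on the shell. Let $\rho$ be a smooth nondecreasing function that vanishes exactly on $(-\infty,h_0]$ and equals $1$ near $1$. Extend $d(\rho(H)\alpha)$ by $\omega$ to a closed form $\omega''$ on $\bP^n$.

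We have $\omega''(V,JV)\ge0$, with strict inequality for $V\neq0$ outside $K=\phi(\{H\le h_0\})$. Moreover $\omega''$ vanishes near $L$ and $\omega''(\beta_i)=0$. So a holomorphic disk in class $\beta_i$ is locally constant on the preimage of the complement of $K$. As its boundary lies on $L$, the disk is contained in $K$.

These disks have minimal area and are therefore simple \cite{Laz11}. They become regular after a generic perturbation of $J$ in the interior of $K$. The same argument applies to $T\subset\bC^n$, with the same $J$ on $E_\eta$. Hence $n_{\beta_i}$ equals the corresponding count for $T\subset\bC^n$, which is $\pm1$ \cite{CO06}.
\end{proof}

From now on we change the signs of the variables so that each $x_i$ has coefficient $1$ in $W_L$. This affects neither the set of monomials of $W_L$ nor the constant terms of its powers.

\subsection{Lifting four-dimensional embeddings}\label{subsec:lift}
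We treat the two families of perfect ellipsoids together and call them \emph{branches}. They are given by the following data, where $\bar\eta=(\bar\eta_3,\dots,\bar\eta_n)$.
\begin{itemize}
\item \emph{Fibonacci branch:} $\sigma=3$, $\nu_j=1$ for all $j$, and $\bar\eta=(1,\dots,1)$.
\item \emph{Pell branch:} $\sigma=2$, $\nu_j=2$ for even $j$, $\nu_j=1$ for odd $j$, and $\bar\eta=(2,1,\dots,1)$.
\end{itemize}
On both branches $|\bar\eta|=n+1-\sigma$, and the product of the entries of $\bar\eta$ is $v:=\nu_j\nu_{j+1}$. Define integers by
\[ g_{-1}=g_0=1,\qquad D_j=\nu_jg_j,\qquad g_{j+1}=\sigma D_j-g_{j-1}. \]
Thus $(D_j)_{j\ge-1}$ is $(1,1,2,5,13,\dots)$ on the Fibonacci branch and $(1,2,3,10,17,\dots)$ on the Pell branch. It is nondecreasing, because $D_{j+1}\ge2D_j-D_{j-1}$. For $j\ge0$ put
\[ d_j=D_{j-1}D_j,\qquad t_j=\frac{g_j}{D_{j-1}},\qquad u_j=\frac{g_{j-1}}{D_j},\qquad \eta^j=(t_j,u_j,\bar\eta). \]

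\begin{lemma}\label{lem:numbers}
For $j\ge0$ the following hold.
\begin{enumerate}
\item[a)] The integer $g_{j-1}$ is coprime to $D_j$ and to $g_{j+1}$.
\item[b)] $vt_ju_j=1$, \ $t_{j+1}+u_j=\sigma$, \ $t_{j+1}-t_j=1/d_j$ \ and \ $u_j-u_{j+1}=1/d_{j+1}$.
\item[c)] The entries of $\eta^j$ have product $1$ and sum $n+1-1/d_j$. Up to the order of the axes, the $E_{\eta^j}$ are exactly the perfect ellipsoids.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\nu_{j+1}=\nu_{j-1}$, we have $g_{j+1}D_{j-1}=g_{j-1}D_{j+1}$. Let $R_j=g_{j+1}D_{j-1}-g_jD_j$. Then $R_0=1$ on both branches, and
\[ R_{j+1}=(\sigma D_{j+1}-g_j)D_j-g_{j+1}D_{j+1}=g_{j-1}D_{j+1}-g_jD_j=R_j. \]
So $R_j=1$ for all $j$. This gives $\gcd(g_{j-1},D_j)=1$ and $t_{j+1}-t_j=1/d_j$. A common divisor of $g_{j-1}$ and $g_{j+1}$ divides $\sigma D_j$, hence $\sigma$. But the recursion shows that every $g_j$ is $\pm1$ modulo $\sigma$, which proves a).

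The first two identities in b) follow from the definitions, and the last follows from the second and third. Finally $t_0=1$ and $t_{j+1}=\sigma-1/(vt_j)$. So $t_j$ equals $r_j$ or $s_j$ according to the branch, and c) follows.
\end{proof}

\begin{prop}\label{prop:exist}
Every perfect ellipsoid satisfies $E_{\eta^j}\emb B(1)\emb\bP^n$.
\end{prop}

\begin{proof}
We use three published results.
\begin{itemize}
\item $E(1,r_j^2)\emb E(r_j,r_j)$, by \cite[Theorem 1.1.2]{MS12}.
\item $E(1,2s_j^2)\emb E(s_j,2s_j)$, by \cite[Theorem 1.3 and Corollary 1.6]{FM15}, where $2s_j^2$ is denoted by $\alpha_j$.
\item If $E(a_1,a_2)\emb E(b_1,b_2)$, then $E(a_1,a_2,a_3,\dots,a_n)\emb E(b_1,b_2,a_3,\dots,a_n)$ for all $a_3,\dots,a_n$, by \cite[Proposition 2.1]{BH11}.
\end{itemize}
The first and third give the Fibonacci branch. The second and third embed each ellipsoid of the Pell branch into $E(1,2,\frac12,1,\dots,1)$. Up to order, this is the Fibonacci ellipsoid with $j=1$.
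\end{proof}

\section{A Wall-Crossing Formula for the Perfect Ellipsoids}\label{sec:wall}

We now show that the potential of a central torus depends only on the shape of the ellipsoid. From this we derive a formula relating the potentials of consecutive perfect ellipsoids. The \emph{periods} of a Laurent polynomial $W$ are the constant terms of the powers $W^N$.

\begin{Theorem}[{\cite[Theorem 1.1 and Corollary 1.2]{Ton18}}]\label{thm:ton}
The disk potentials of any two monotone Lagrangian tori in a closed monotone symplectic manifold have the same periods.
\end{Theorem}

By the \emph{periods of $\bP^n$} we mean those of the Clifford potential $x_1+\dots+x_n+(x_1\cdots x_n)^{-1}$; see \cite{CO06}.

\begin{defn}
A \emph{normalised series} is a formal sum $W=x_1+\dots+x_n+\sum_{d\ge1}W_d$, where $W_d$ is a finite $\bQ$-linear combination of monomials of degree $d$. A monomial $x^{-k}$ of degree $d$ is \emph{$\eta$-admissible} if $k\le d\eta$.
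\end{defn}

A product of $N$ monomials with degrees adding up to $d$ has exponent sum $N-(n+1)d$. So the periods of a normalised series are finite sums. Define a linear functional $\Lambda$ by $\Lambda(x^{-k})=1/(k_1!\cdots k_n!)$ if $k\ge0$, and $\Lambda(x^{-k})=0$ otherwise.

\begin{lemma}\label{lem:compare}
Let $|\eta|<n+1$.
\begin{enumerate}
\item[a)] In each degree $d\ge1$ there is at most one $\eta$-admissible monomial $x^{-k}$, and it has $k\ge0$.
\item[b)] Let $W$ and $W'$ be normalised series with the same periods. Suppose that all their monomials of degree less than $N$ are $\eta$-admissible. Then $W_d=W'_d$ for $d<N$, and $\Lambda(W_N)=\Lambda(W'_N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) If $k\ne k'$ were both admissible, their entrywise maximum would be at most $d\eta$ and would have sum at least $(n+1)d$. This is impossible. Also $k_i\ge|k|-d|\eta|+d\eta_i>-1$.

b) The constant term of $W^{(n+1)d}$ comes from products of monomials whose degrees add up to $d$. A product with a factor of degree $d$ has all its other factors among the $x_i$. By the multinomial theorem, these products contribute $((n+1)d)!\,\Lambda(W_d)$. The remaining products involve only $W_1,\dots,W_{d-1}$. So if $W$ and $W'$ agree in degrees less than $d$, then $\Lambda(W_d)=\Lambda(W_d')$. For $d<N$, part a) turns this into $W_d=W'_d$, and the claim follows by induction.
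\end{proof}

\begin{prop}\label{prop:unique}
Suppose $|\eta|<n+1$ and $E_\eta\emb\bP^n$. Then there is a unique normalised series $W[\eta]$ that has the periods of $\bP^n$ and only $\eta$-admissible monomials. It is a Laurent polynomial. For $\lambda<1$ close to $1$, it is the potential of the central torus of every embedding of $E_{\eta/\lambda}$.
\end{prop}

\begin{proof}
Uniqueness is Lemma \ref{lem:compare}. Let $\lambda<1$ satisfy $|\eta|/\lambda<n+1$, and take any embedding of $E_{\eta/\lambda}$. By Lemmas \ref{lem:support} and \ref{lem:basic} and Theorem \ref{thm:ton}, the potential of its central torus is normalised, is $(\eta/\lambda)$-admissible, and has the periods of $\bP^n$. Admissibility for one value of $\lambda$ implies it for all smaller values. So by Lemma \ref{lem:compare} all these potentials coincide, and letting $\lambda\to1$ shows that they are $\eta$-admissible.
\end{proof}

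Fix a branch. By Proposition \ref{prop:exist} we may set
\[ W^j=W[\eta^j],\qquad V^j=W^j-\sum_{i\ge3}x_i,\qquad q=\prod_{i\ge3}x_i^{-\bar\eta_i},\qquad z_j=q^{D_j}x_1^{-g_{j+1}}x_2^{-g_{j-1}}. \]
Multiplying a monomial $x^{-k}$ by $z_j$ raises its degree by $D_j$ and adds $D_j(t_{j+1},u_j,\bar\eta)$ to $k$. An $\eta^j$-admissible monomial has degree at most $d_j$, by Lemma \ref{lem:numbers}c). In degree $d_j$ the admissible monomial is $x^{-d_j\eta^j}$.

\begin{Theorem}\label{thm:wall}
For every $j\ge0$ the following hold.
\begin{enumerate}
\item[i)] Each monomial of degree $d$ in $V^j$ has the form $q^dx_1^{-k_1}x_2^{-k_2}$, with $k_1+k_2=\sigma d-1$.
\item[ii)] The monomial $x^{-d_j\eta^j}$ occurs in $W^j$.
\item[iii)] The terms of $V^j$ with $k_2=du_j$ add up to $x_1G_j(z_j)^{g_{j-1}}$, where $G_j$ is a polynomial of degree $\nu_{j-1}$ with $G_j(0)=1$. Moreover,
\[ W^{j+1}=W^j\bigl(x_1G_j(z_j)^{-g_{j-1}},\ x_2G_j(z_j)^{g_{j+1}},\ x_3,\dots,x_n\bigr). \]
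\end{enumerate}
\end{Theorem}

\begin{proof}
Assume i) and ii) for $j$. We prove iii) for $j$, and i) and ii) for $j+1$.

Since $u_j=g_{j-1}/D_j$ is in lowest terms, the monomials of $V^j$ with $k_2=du_j$ have the form $x_1z_j^l$. They have degree $lD_j\le d_j$, and by ii) the one with $l=D_{j-1}$ occurs. So these terms add up to $x_1f(z_j)$, where $f$ is a polynomial of degree $D_{j-1}$ with $f(0)=1$. Consider the formal substitution
\[ \Phi\colon\quad x_1\mapsto x_1f(z_j)^{-1},\qquad x_2\mapsto x_2f(z_j)^{g_{j+1}/g_{j-1}},\qquad x_i\mapsto x_i\quad(i\ge3), \]
where the powers of $f$ are expanded as power series in $z_j$ with constant term $1$. It fixes $z_j$ and multiplies each monomial by a power series in $z_j$. The image of a monomial can have a constant term only if that monomial is a power of $z_j$, and such monomials are fixed. Hence $\Phi$ preserves constant terms, and $\widetilde W=\Phi(W^j)$ is a normalised series with the periods of $\bP^n$.

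The substitution sends $x_1f(z_j)$ to $x_1$. The other monomials of $V^j$, including $x_2$, satisfy
\begin{equation}\label{eq:side}
k_1\le dt_{j+1},\qquad k_2<du_j,\qquad k_i=d\bar\eta_i\quad(i\ge3).
\end{equation}
The first inequality is strict except for $x_2$, because $t_j<t_{j+1}$. Multiplication by $z_j$ preserves \eqref{eq:side}, and also preserves strictness. So every monomial of positive degree in $\widetilde W$ satisfies \eqref{eq:side}. Those with $k_1=dt_{j+1}$, together with $x_2$, add up to $x_2f(z_j)^{g_{j+1}/g_{j-1}}$.

Fix $N$. For small $\epsilon>0$, all monomials of degree at most $N$ in $\widetilde W$ are admissible for the vector $(t_{j+1},u_j-\epsilon,\bar\eta)$, whose sum is $n+1-\epsilon$. The same is true for $W^{j+1}$, since $u_{j+1}<u_j$. As $N$ is arbitrary, Lemma \ref{lem:compare} gives $\widetilde W=W^{j+1}$. This proves i) for $j+1$.

Now $W^{j+1}$ is a Laurent polynomial, so $f^{g_{j+1}/g_{j-1}}$ is a polynomial. Since $g_{j-1}$ and $g_{j+1}$ are coprime, the multiplicity of every root of $f$ is divisible by $g_{j-1}$. Thus $f=G_j^{g_{j-1}}$ with $G_j(0)=1$ and $\deg G_j=\nu_{j-1}$, which proves iii). The polynomial $G_j^{g_{j+1}}$ has degree $D_{j+1}$. So $W^{j+1}$ contains the monomial $x_2z_j^{D_{j+1}}$, of degree $d_{j+1}$. This proves ii) for $j+1$.

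It remains to start the induction. On the Fibonacci branch $W^0$ is the Clifford potential by uniqueness, and it satisfies i) and ii). The step above then gives
\[ W^1=\sum x_i+\frac{2q}{x_1^2}+\frac{q^2}{x_1^4x_2}. \]
Exchanging the first and third coordinates turns $\eta^1$ on the Fibonacci branch into $\eta^0$ on the Pell branch. So on the Pell branch, with its own $q$,
\[ W^0=\sum x_i+\frac{2q}{x_1}+\frac{q^2}{x_1^2x_2}. \]
This also satisfies i) and ii).
\end{proof}

\begin{example}\label{ex:pell}
On the Pell branch $z_0=q^2x_1^{-3}x_2^{-1}$ and $G_0=1+z_0$. Therefore
\[ V^1=x_1+x_2(1+z_0)^3+\frac{2q}{x_1}(1+z_0). \]
It contains the term $2q^3x_1^{-4}x_2^{-1}$, which has degree $3$ and $k_2=3u_1$.
\end{example}

\begin{remark}
On the Fibonacci branch, $(1,g_{j-1},g_j)$ is a Markov triple, and the substitution in iii) has the shape of the solid mutation formula of \cite{CHW23}. We do not need to identify the central tori with lifted Vianna tori.
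\end{remark}

\section{Classifying the Ellipsoids in $\bP^n$}

We compare the potential of an arbitrary large ellipsoid with $W^1,W^2,\dots$ in turn. At each stage the comparison forces one entry of $\eta$ to be larger than we knew before, and the volume constraint limits which entry this can be.

\subsection{Newton polytopes}
The Newton polytope of a Laurent polynomial is the convex hull of its exponents. Let $e_1,\dots,e_n$ be the standard basis of $\bZ^n$.

\begin{lemma}\label{lem:newton}
The Newton polytope of $W^j$ is the simplex with vertices $e_1,\dots,e_n$ and $-d_j\eta^j$. A large ellipsoid is contained in at most one perfect ellipsoid.
\end{lemma}

\begin{proof}
For an $\eta^j$-admissible monomial $x^{-k}$ of degree $d$, the expression
\[ -k=\sum_i(d\eta^j_i-k_i)\,e_i+\frac d{d_j}\,(-d_j\eta^j) \]
is a convex combination. All the vertices occur in $W^j$, by Theorem \ref{thm:wall}ii).

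Suppose a large ellipsoid $E_\eta$ lies in a perfect ellipsoid $E_{\eta'}$. Then $W[\eta]=W[\eta']$ by uniqueness. The vertex of the Newton polytope with negative entries determines $\eta'$, so $\eta'$ is determined by $\eta$.
\end{proof}

We need a monomial of small positive degree on the edge from $e_1$ to $-d_j\eta^j$. For $j\ge1$ put $m_j=\nu_{j-1}D_j$, except that $m_1=3$ on the Pell branch.

\begin{lemma}\label{lem:edge}
For $j\ge1$, the potential $W^j$ contains a monomial with $k_2=du_j$ and $1\le d\le m_j$.
\end{lemma}

\begin{proof}
The lowest nonconstant term of $G_j^{g_{j-1}}$ has degree at most $\deg G_j=\nu_{j-1}$ in $z_j$. So Theorem \ref{thm:wall}iii) gives such a monomial with $d\le\nu_{j-1}D_j$. The exceptional case is Example \ref{ex:pell}.
\end{proof}

\subsection{Classifying ellipsoids by induction}
In this subsection we assume $|\eta|<n+1$ and $E_\eta\emb\bP^n$. Comparing volumes gives $\eta_1\cdots\eta_n\ge1$. On each branch, and for $j\ge1$, consider the condition
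\begin{equation}
\eta_1\ge t_j\qquad\text{and}\qquad\eta_i\ge\bar\eta_i\ \text{ for all } i\ge3. \tag{$*_j$}
\end{equation}
We will repeatedly use that $y\le y_0\exp(y-y_0)$ whenever $y\ge y_0\ge1$.

\begin{lemma}\label{lem:start}
Either $\eta\ge(1,\dots,1)$, or $(*_1)$ holds on the Fibonacci branch after a permutation of the coordinates.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:compare}b) with $N=1$ to $W[\eta]$ and the Clifford potential. It shows that $W[\eta]$ has a monomial of degree $1$. So there is $k\in\bZ^n$ with $0\le k\le\eta$ and $|k|=n$. Let $m$ be the number of zero entries of $k$. If $m=0$, then $\eta\ge k=(1,\dots,1)$.

Suppose $m\ge1$, and put $\delta=\sum_{k_i>0}(\eta_i-k_i)$. The $m$ entries $\eta_i$ with $k_i=0$ have sum less than $1-\delta$. The nonzero $k_i$ have product at most $\prod_{k_i>0}2^{k_i-1}=2^m$. By the inequality of arithmetic and geometric means,
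\[ 1\le\eta_1\cdots\eta_n<2^m\exp(\delta)\Bigl(\frac{1-\delta}m\Bigr)^m\le\Bigl(\frac2m\Bigr)^m. \]
Hence $m=1$, and $k$ is a permutation of $(2,0,1,\dots,1)$.
\end{proof}

\begin{lemma}\label{lem:volume}
Fix a branch.
\begin{enumerate}
\item[a)] Suppose $(*_j)$ holds, where $j\ge2$ on the Fibonacci branch and $j\ge1$ on the Pell branch. Then $\eta_i<\bar\eta_i+1/m_j$ for all $i\ge3$.
\item[b)] The condition $(*_j)$ fails for all sufficiently large $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) Put $\delta=(\eta_1-t_j)+\sum_{i\ge3}(\eta_i-\bar\eta_i)\ge0$. The inequality $|\eta|<n+1$ says that $\eta_2<\sigma-t_j-\delta=u_{j-1}-\delta$. The entries of $\eta$ other than $\eta_2$ have product at most $vt_j\exp(\delta)=\exp(\delta)/u_j$. Therefore
\begin{equation}\label{eq:vol}
u_j(1-\delta)\le u_j\exp(-\delta)\le\eta_2<u_{j-1}-\delta .
\end{equation}
Since $u_{j-1}-u_j=1/d_j$, we obtain $\delta<1/\bigl(d_j(1-u_j)\bigr)$. It remains to check that $d_j(1-u_j)\ge m_j$.
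\begin{itemize}
\item On the Fibonacci branch with $j\ge2$ we have $D_{j-1}\ge2$ and $u_j\le\frac12$. So $d_j(1-u_j)\ge D_j=m_j$.
\item On the Pell branch with $j=1$ we have $d_1(1-u_1)=4\ge m_1$.
\item On the Pell branch with $j\ge2$ we have $D_{j-1}\ge3$ and $u_j\le\frac13$. So $d_j(1-u_j)\ge2D_j\ge m_j$.
\end{itemize}

b) The sequence $t_j$ increases to a limit $t$, and $u_j$ decreases to $u=\sigma-t=1/(vt)<1$. If $(*_j)$ holds for infinitely many $j$, then $\eta_1\ge t$. Repeat the derivation of \eqref{eq:vol} with $t$ in place of $t_j$. It gives $u(1-\delta)<u-\delta$ for some $\delta\ge0$, which is impossible.
\end{proof}

\begin{prop}\label{prop:induction}
Suppose $(*_j)$ holds on one of the branches, for some $j\ge1$. Then at least one of the following is true:
\begin{enumerate}
\item[i)] $\eta\ge\eta^j$;
\item[ii)] $(*_{j+1})$ holds on the same branch;
\item[iii)] the branch is the Fibonacci branch, $j=1$, and $(*_1)$ holds on the Pell branch after a permutation of the coordinates.
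\end{enumerate}
\end{prop}

\begin{proof}
Assume that i) fails, so $\eta_2<u_j$. By $(*_j)$, a monomial of $W^j$ is $\eta$-admissible unless $k_2>d\eta_2$. The monomial of Lemma \ref{lem:edge} is not $\eta$-admissible. Let $x^{-k}$ be a monomial of $W^j$ of least degree that is not $\eta$-admissible, and let $N$ be its degree. Then $1\le N\le m_j$.

By Lemma \ref{lem:compare}a), applied to $\eta^j$, this is the only monomial of degree $N$ in $W^j$, and $k\ge0$. Hence $\Lambda(W^j_N)\ne0$. Lemma \ref{lem:compare}b), applied to $W^j$ and $W[\eta]$, now shows that $W[\eta]$ has a monomial $x^{-k'}$ of degree $N$. We have $k'\le N\eta$, so $k'_2\le N\eta_2<k_2$. As $|k'|=|k|$, there is an index $i\ne2$ with
\[ N\eta_i\ge k'_i\ge k_i+1. \]

If $i=1$, then Theorem \ref{thm:wall}i) gives
\[ N\eta_1\ge k_1+1=\sigma N-k_2\ge N(\sigma-u_j)=Nt_{j+1}, \]
which is ii).

If $i\ge3$, then $k_i=N\bar\eta_i$, so $\eta_i\ge\bar\eta_i+1/m_j$. By Lemma \ref{lem:volume}a) we must be on the Fibonacci branch with $j=1$. There $m_1=2$, so $\eta_i\ge\frac32$ and $\eta_1\ge2$. Reorder the coordinates so that $\eta$ begins with $(\eta_i,\eta_2,\eta_1)$. This gives $(*_1)$ on the Pell branch.
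\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Proposition \ref{prop:exist} gives $(3)\Rightarrow(1)\Rightarrow(2)$. For $(2)\Rightarrow(3)$, let $E_\eta\emb\bP^n$ be large. By Lemma \ref{lem:start}, either $E_\eta\subset B(1)$, which is perfect, or we may assume $(*_1)$ on the Fibonacci branch. Now apply Proposition \ref{prop:induction} repeatedly. Case iii) occurs at most once, and case ii) occurs only finitely often by Lemma \ref{lem:volume}b). So we reach case i), and $E_\eta\subset E_{\eta^j}$ after a permutation of the coordinates.

Next let $X_\Omega\emb\bP^n$ be a convex toric domain containing a large ellipsoid $E_\eta$. By what we have just proved, we may assume $\eta\ge\eta^j$, and then $W[\eta]=W^j$. For $\lambda<1$ close to $1$, this is the potential of the central torus of an embedding of $X_{\lambda\Omega}$. It contains the monomial $x^{-d_j\eta^j}$. By Lemma \ref{lem:support}, $\eta^j\cdot p\le1$ for all $p\in\lambda\Omega$. Letting $\lambda\to1$ gives $X_\Omega\subset E_{\eta^j}$. \qed

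\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:capacity}]
The ellipsoid $E(a/\mu)$ is large exactly when $\mu<h(a)$. So $a\in C_b$ if and only if $E(a/\mu)$ is large and contained in $E(b)$ for some $\mu$. If $a$ lies in two cones, then any $\mu$ slightly less than $h(a)$ works for both. The cones are therefore disjoint by Lemma \ref{lem:newton}.

For $\mu<h(a)$, Theorem \ref{thm:main} says that $E(a)\emb B(\mu)$ if and only if $\mu\ge\max_ia_i/b_i$ for some perfect $E(b)$. This gives both statements about $c$. If $E(a)$ fully fills $B(\mu)$ with $\mu<h(a)$, then $E(a/\mu)$ lies in a perfect ellipsoid of the same volume, and so equals it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quadric}]
We use two consequences of Opshtein's construction, recorded in \cite[\S4 and \S5.2]{BH13}. First, $E(1,2,1,\dots,1)\emb Q^n$. Second, $E(a)\emb Q^n$ implies $E(a,\frac12)\emb\bP^{n+1}$. The first fact and the results quoted in Proposition \ref{prop:exist} give the embeddings.

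Conversely, let $E_\eta\emb Q^n$ with $|\eta|<n$. By the second fact and Theorem \ref{thm:main} for $\bP^{n+1}$, the vector $(\eta,2)$ dominates a permutation of some $\eta^j$. Comparing sums, the entry $\gamma$ of $\eta^j$ that is matched with $2$ satisfies $0\le2-\gamma<1/d_j$. An entry of $\eta^j$ that is less than $2$ is either at most $1$, or equal to $s_j<\frac74$ with $d_j\ge6$. Neither can satisfy this inequality, so $\gamma=2$. Thus $\eta^j$ is, up to order, on the Pell branch, and deleting the entry $2$ gives the claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:wps}]
Let $\mathcal X$ be the total space of the smoothing, let $X_0$ be its central fibre, and put $d=(1+|k|)/(n+1)$. For sufficiently divisible $m$, extend the monomial basis of $H^0(X_0,-mK_{X_0})$ to sections of $-mK_{\mathcal X}$. These embed the fibres near $X_0$ in a projective space. Pull back the Fubini--Study form and divide it by $m(n+1)$. By Moser's theorem, the nearby fibres are then symplectomorphic to $\bP^n$ with lines of area $1$.

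On $X_0$ this form is torus invariant, with moment polytope $\{p\ge0:k\cdot p\le d\}$. The smooth affine chart at the vertex of weight $1$ is therefore symplectomorphic to the interior of $E_{k/d}$. The family is smooth along this chart, so symplectic parallel transport carries each compact subset of it into the nearby fibres. Hence $E_{k/d}\emb\bP^n$.

This ellipsoid is large, since $|k/d|=n+1-1/d$. Since the anticanonical degree is constant in the family, the entries of $k/d$ have product $1$. By Theorem \ref{thm:main}, $k/d=\eta^j$ after a permutation, and comparing sums gives $d=d_j$. Thus
\[ k=(g_jD_j,\ g_{j-1}D_{j-1},\ d_j\bar\eta),\qquad 1+g_jD_j+g_{j-1}D_{j-1}=\sigma d_j. \]
With $\{x,y\}=\{g_{j-1},g_j\}$, the two branches give the two forms in the statement.
\end{proof}

\end{document}
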